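\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\vf}{\varphi}
\newcommand{\T}{^{\top}}
\newcommand{\bra}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Sec}[1]{\vskip.35in\centerline{\large\bf #1}\nobreak\medskip}
\newcommand{\St}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\St{Proof}}

\title{The Calabi--Yau Theorem for G\aa rding Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}
\smallskip

We study the generalized Calabi--Yau equation $\g(I+\Hess u)=e^{f+c}$ of Harvey and
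Lawson, where $\g$ is a G\aa rding--Dirichlet operator on a compact manifold with a
$G$-structure. We prove that it always has a smooth solution if the dual function $\g^*$
satisfies an algebraic ``angle condition''. Nothing is assumed about curvature or torsion.
This solves the Lagrangian Monge--Amp\`ere equation on every compact symplectic manifold,
applies to $G_2$- and Spin(7)-structures, and contains the real and complex Hessian
equations.

The constant in the angle condition is sharp, and existence is false in general, even for
parallel operators. It fails on K\"ahler surfaces for operators which interpolate between
the real and complex determinants. For the quaternionic determinant it holds on
quaternion-K\"ahler manifolds of non-negative scalar curvature, and fails on certain compact
quaternionic hyperbolic manifolds.

\bigskip
\centerline{\bf Table of Contents}
\smallskip
\begin{enumerate}
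\item[1.] Introduction
\item[2.] The Dual Function and the Equation
\item[3.] The Angle Condition
\item[4.] Operators which Satisfy the Angle Condition
\item[5.] Compactness in the Uniform Norm
\item[6.] Differentiating the Equation by Duality
\item[7.] The Existence Theorems
\item[8.] Persistence of a Cusp
\item[9.] Between the Real and Complex Determinants
\item[10.] Quaternionic Hyperbolic Manifolds
\end{enumerate}

\Sec{1. Introduction}

Let $\g$ be a homogeneous polynomial of degree $N$ on the space $S(n)$ of real symmetric
matrices, with $\g(I)>0$. It is a {\bf G\aa rding--Dirichlet operator} if
$t\mapsto\g(tI+A)$ is real-rooted for every $A$, and the component $\G$ of $I$ in
$\{\g>0\}$ contains the positive definite matrices. All our operators will be
{\bf complete}: they do not factor through restriction to a proper subspace of $\R^n$.

Suppose $\g$ is invariant under a closed group $G\subset{\rm O}(n)$. Let $X$ be a compact
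connected riemannian $n$-manifold without boundary which carries a {\bf $G$-structure}, that
is, a smooth reduction of its orthonormal frame bundle to $G$. Evaluating $\g$ in
$G$-frames gives the {\bf generalized Calabi--Yau equation}
\[
\g(I+\Hess u)=e^{f+c},\qquad I+\Hess u\in\G,\qquad \sup u=0. \tag{1.1}
\]
We say that {\bf the Calabi--Yau Theorem holds} for $\g$ on $X$ if for each
$f\in C^\infty(X)$ exactly one pair $(u,c)\in C^\infty(X)\times\R$ satisfies (1.1).

In their paper on duality [HL$_1$], Harvey and Lawson prove uniqueness and raise the question
of existence. Here that question is answered as follows.

\smallskip
$\bullet$ Existence holds {\bf on every $X$} under an algebraic condition on $\g$.

$\bullet$ Existence holds {\bf for every parallel $\g$} under a curvature condition on $X$.

$\bullet$ Existence is {\bf false in general}, and the constant in the algebraic condition
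cannot be improved.

\bigskip
\centerline{\bf Existence}
\medskip

The algebraic condition concerns the dual function $\g^*$ of [HL$_1$], which is defined on
the cone of coefficient matrices $a$ of the linearizations of $\g$. Write $a=\s\s\T$, and
suppose the unit vector $\xi$ lies nearly in the kernel of $a$. Roughly, the {\bf angle
condition} asks that each rank-one matrix $\xi p\T\s$ be within $45^\circ$ of a direction in
which $\s$ can move without decreasing $\g^*(\s\s\T)$. It is the case $\theta=\frac12$ of a
scale of conditions $(A_\theta)$, which weaken as $\theta$ grows (Definition 3.1).

\St{THEOREM 7.1} {\sl If $\g$ is $G$-invariant and satisfies the angle condition, then the
Calabi--Yau Theorem holds for $\g$ on every compact manifold with a $G$-structure.}

\medskip
In Section 4 the condition is checked for the following operators. On
$\C^m=(\R^{2m},J)$ we write $A=A_\C+A_{\rm sk}$ with $A_\C=\frac12(A+J\T AJ)$.

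\smallskip
$\bullet$ {\bf Real operators.} All ${\rm O}(n)$-invariant $\g$.

$\bullet$ {\bf Complex operators.} All ${\rm U}(m)$-invariant $\g$ which depend only on $A_\C$.

$\bullet$ {\bf Lagrangian operators.} All ${\rm U}(m)$-invariant $\g$ which depend only on
$\tr A$ and $A_{\rm sk}$. The main one is the Lagrangian Monge--Amp\`ere operator of [HL$_3$],
\[
\g_{\rm Lag}(A)=\prod_{\pm\cdots\pm}\bigl(\tfrac12\tr A\pm\mu_1\pm\cdots\pm\mu_m\bigr),
\]
where $\pm\mu_j$ are the eigenvalues of $A_{\rm sk}$.

$\bullet$ {\bf Exceptional determinants.} The determinant of the quadratic form
$\omega\mapsto\tr(\omega\T A\omega)$ on the Lie algebra of $G_2\subset{\rm SO}(7)$, or of
${\rm Spin}(7)\subset{\rm SO}(8)$.

\smallskip\noindent
The condition also passes to products. We single out one case.

\St{Corollary 7.2} {\sl The Calabi--Yau Theorem holds for the Lagrangian Monge--Amp\`ere
operator on every compact almost hermitian manifold. In particular it holds on every compact
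symplectic manifold, for every compatible metric.}

\medskip
For arbitrary $\g$ we have a second, easier, theorem. Let $R_\xi=R(\cdot,\xi)\xi$ be the
Jacobi operator, so that $R_\xi\ge0$ on the round sphere.

\St{THEOREM 7.3} {\sl If the $G$-structure is torsion-free and $R_\xi\in\overline\G$ for all
$\xi\in TX$, then the Calabi--Yau Theorem holds for $\g$ on $X$.}

\medskip
This covers the quaternionic Monge--Amp\`ere operator on every compact quaternion-K\"ahler
manifold of non-negative scalar curvature (Corollary 7.4).

\bigskip
\centerline{\bf Non-existence}
\medskip

On $\C^2$ consider the ${\rm U}(2)$-invariant operators
\[
\g_s(A)={\det}_\R\bigl(sA+(1-s)J\T AJ\bigr),\qquad \tfrac12\le s\le1. \tag{1.2}
\]
At $s=\frac12$ this is the square of the complex determinant, and at $s=1$ it is the real
determinant. Theorem 7.1 applies at both ends. In between, $\g_s$ satisfies $(A_s)$.

\St{THEOREM 9.1} {\sl For each $\frac12<s<1$ there are a compact K\"ahler surface $X$ and
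$f\in C^\infty(X)$ such that (1.1), with $\g=\g_s$, has no $C^2$ solution for any $c$. Thus
Theorem 7.1 fails under $(A_\theta)$ for every $\theta>\frac12$.}

\St{THEOREM 10.1} {\sl For each $m\ge2$ there are a compact quaternionic hyperbolic manifold
$X^{4m}$ and $f\in C^\infty(X)$ such that (1.1), with $\g$ the quaternionic Monge--Amp\`ere
operator, has no $C^2$ solution for any $c$.}

\medskip
We do not claim that the angle condition is necessary for each individual operator.

\bigskip
\noindent{\bf Concerning Earlier Work.}

The real and complex cases of Theorem 7.1 are known. For the real case see [De], [U], [Sz].
The complex case begins with Yau [Y]. It continues through [TW], [HMW], [DK], [Sz] on complex
manifolds, and [CTW], [CHZ], [HZ] on almost complex manifolds. The hyperk\"ahler case of
Corollary 7.4 is due to Dinew and Sroka [DS] and to Gentili and Vezzoni [GV]. In all these
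papers the operator is a function of the eigenvalues of a real, complex or quaternionic
hermitian matrix.

Convex equations which are not of this spectral type have been taken up on manifolds by
Delloque [Dq]. In euclidean domains, Pidaparthy and Rubinstein [PR] solve the classical
Dirichlet problem whenever $G$ is transitive on the sphere. Their examples include
$\g_{3/4}$ and the quaternionic determinant, so Theorems 9.1 and 10.1 show that closed
manifolds behave differently.

Three ideas in our proof are borrowed. Section 5 follows the use of the Alexandrov maximum
principle by B\l ocki [Bl] and Sz\'ekelyhidi [Sz]. Comparison with a nearby admissible
function is due to Guo and Song [GS]; our test function in Section 7 is close to the one
with which Huang, Zhang and Zhang [HZZ] bound the complex Hessian linearly by the gradient.
Varying the matrix $\s$ is in the spirit of Krylov's quasi-derivatives [K].

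\Sec{2. The Dual Function and the Equation}

For matrices of equal size put $\bra PQ=\tr(P\T Q)$ and $|P|^2=\bra PP$. Vectors are columns,
and $\xi\wedge p=\xi p\T-p\,\xi\T$. We need the following facts from [G\aa r] and
[HL$_1$, \S\S2, 3, 7, 10].

\smallskip
(1) Write $\g(tI+A)=\g(I)\prod_j(t+\lambda_j(A))$. Then $\G=\{\text{all }\lambda_j>0\}$ is a
convex cone, and $\g^{1/N}$ is concave on it. Hence $\g(A+B)\ge\g(A)$ for
$A,B\in\overline\G$. The {\bf edge} $E=\{\text{all }\lambda_j=0\}$ is a linear subspace, and
$\g$ is invariant under translation by $E$.

(2) The polar cone $\G^0\subset E^\perp$ consists of matrices $\ge0$. Its relative interior
$\G^*$ is the set of $a\in E^\perp$ which are positive on $\overline\G-E$. Completeness means
that all elements of $\G^*$, or equivalently one of them, are positive definite.

(3) Put $F=\log\g$. Then $A\mapsto D_AF$ maps $\G$ onto $\G^*$, and $\bra{D_AF}A=N$.

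(4) The {\bf dual function} is given by $\g^*(D_AF)=1/\g(A)$. It is homogeneous of degree
$N$, and $F^*=\log\g^*$ satisfies
\[
\bra aA\ \ge\ N+F(A)+F^*(a)\qquad\text{for }A\in\G,\ a\in\G^*, \tag{2.1}
\]
with equality when $a=D_AF$. So $F^*(a)=\min_A(\bra aA-F(A)-N)$.

\St{Lemma 2.1} {\sl Let $A\in\G$, $|F(A)|\le C_0$ and $a=D_AF$. Then $\tr a\ge c(C_0)>0$. If
also $\tr a\le C_1$, then $a\ge c(C_0,C_1)I$ with $c(C_0,C_1)>0$.}

\pf We have $\tr a=\sum1/\lambda_j(A)$, and $\prod\lambda_j(A)$ is bounded above and below.
The first claim follows from the GM-AM inequality. If $\tr a\le C_1$, all $\lambda_j(A)$ lie
in a compact subset of $(0,\infty)$. The quadratic form $\sum\lambda_j^2$ is positive
definite on $S(n)/E$. So $A$ lies in a compact subset of $\G/E$, and $a$ in a compact subset
of $\G^*$. \qed

\medskip
It costs nothing to allow lower order terms. Fix a smooth symmetric 2-tensor $\chi$ with
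values in $\G$, and a smooth bundle map $Z:T^*X\to{\rm Sym}^2T^*X$. Put
\[
A[u]=\chi+\Hess u+Z(du),
\]
call $u$ {\bf admissible} if $A[u]\in\G$ everywhere, and consider
\[
F(A[u])=f+c,\qquad u\text{ admissible},\qquad\sup u=0. \tag{2.2}
\]
Theorem 7.1 will be proved for (2.2). This includes the equations in
$\omega+i\partial\bar\partial u$ on almost hermitian manifolds. We fix $\kappa>0$ with
$\chi-\kappa I\in\G$.

Uniqueness among $C^2$ solutions is seen as in [HL$_1$, \S4]. The constants agree, as one
sees at the extrema of the difference of two solutions. By concavity the difference is then
a subsolution of a linearized equation, and the strong maximum principle makes it constant.

\Sec{3. The Angle Condition}

\St{Definition 3.1} The operator $\g$ satisfies $(A_\theta)$ if for each $\e>0$ there is
$C_\e$ with the following property. Given $a\in\G^*$ and unit vectors $\xi,p\in\R^n$, there is
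a $C^2$ curve $\s(t)$ of real matrices with $n$ rows, defined near $t=0$, such that
\[
\s(0)\s(0)\T=a,\qquad \s(t)\s(t)\T\in\G^*,\qquad \g^*\bigl(\s(t)\s(t)\T\bigr)\ge\g^*(a), \tag{3.1}
\]
and such that at $t=0$
\[
|\ddot\s|\le C_\e|\s|,\qquad
|\dot\s-\xi p\T\s|\ \le\ \sqrt\theta\,|\s\T p|+\e|\s|+C_\e|\s\T\xi|. \tag{3.2}
\]
The {\bf angle condition} is $(A_{1/2})$.

\St{Lemma 3.2} {\sl If $\g_1$ and $\g_2$ satisfy $(A_\theta)$, so does $\g_1\g_2$.}

\pf The cone of the product is $\G_1\cap\G_2$, with open polar $\G_1^*+\G_2^*$. By (4) in
Section 2, $F^*(a_1+a_2)\ge F_1^*(a_1)+F_2^*(a_2)$, with equality when $a_i=D_AF_i$. Given
$a=D_AF$, take curves $\s_i(t)$ for $a_i=D_AF_i$. The block matrix $(\s_1(t),\s_2(t))$
satisfies (3.1), and (3.2) follows from Minkowski's inequality. \qed

\medskip
Symmetries of $\g$ supply such curves, and then only singular $a$ need be examined.

\St{Lemma 3.3. (The Symmetry Criterion)} {\sl Let $\h\subset\mathfrak{so}(n)$ be the Lie
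algebra of a group preserving $\g$. Suppose that for each $a\in\G^0$, each unit
$\xi\in\ker a$ and each $p$, there are $M\in\h$ and $\Omega\in\mathfrak{so}(n)$ with
\[
|M\s+\s\Omega-\xi p\T\s|^2\le\theta\bra{ap}p,\qquad\text{where }\s=a^{1/2}. \tag{3.3}
\]
Then $\g$ satisfies $(A_\theta)$.}

\pf By homogeneity assume $\tr a=1$. For $a\in\G^*$, every curve
$e^{tM}a^{1/2}e^{t\Omega}$ satisfies (3.1). The triples $(a,\xi,p)$ with $a\in\G^0$, $\tr a=1$
and $|\xi|=|p|=1$ form a compact set. Fix $\e$. By continuity, the closed subset
$\{a\xi=0\}$ is covered by finitely many open sets, on each of which one pair $(M,\Omega)$
gives $|M\s+\s\Omega-\xi p\T\s|<\sqrt\theta|\s p|+\e$. Outside these sets
$|\s\xi|\ge\delta>0$, and the constant curve satisfies (3.2) once $C_\e\ge1/\delta$. \qed

\Sec{4. Operators which Satisfy the Angle Condition}

The groups in this section act irreducibly on $\R^n$. So $D_IF$ is a positive multiple of
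$I$, and completeness is automatic.

\St{Proposition 4.1} {\sl The real, complex and Lagrangian operators satisfy the angle
condition. The operator $\g_s$ satisfies $(A_s)$ for $\frac12<s<1$.}

\pf We check (3.3). Note that $\s\xi=0$.

\smallskip\noindent{\bf The Real Case.} Take $M=\xi\wedge p$ and $\Omega=0$. The left side of
(3.3) vanishes.

\smallskip\noindent{\bf The Complex Case and $\g_s$.} For a complex operator put $s=\frac12$;
here $a\in E^\perp$ commutes with $J$. For $\g_s$ we have $a=sP+(1-s)J\T PJ$ with $P\ge0$. In
both cases $aJ\xi=0$ and $(1-s)\bra{aJp}{Jp}\le s\bra{ap}p$. Take $\Omega=0$ and
$M=(1-s)(\xi\wedge p+J\xi\wedge Jp)\in\mathfrak u(m)$. The left side of (3.3) is
\[
s^2\bra{ap}p+(1-s)^2\bra{aJp}{Jp}\le s\bra{ap}p .
\]

\noindent{\bf The Lagrangian Case.} The edge contains the traceless hermitian matrices. So
after scaling $a+J\T aJ=2I$, and $ae=ce$ implies $aJe=(2-c)Je$. Choose an orthonormal
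eigenbasis $\xi,J\xi,e_2,Je_2,\dots,e_m,Je_m$. We define $(M,\Omega)$ when $p$ is a basis
vector, and extend linearly.

For $p=\xi$ or $J\xi$ take $M=\xi\wedge p\in\mathfrak u(m)$ and $\Omega=0$. The error
$M\s+\s\Omega-\xi p\T\s$ is zero. Let $p=e$ be any other basis vector, with eigenvalue
$c\in[0,2]$, and put $d=2-c$. Take
\[
M=\tfrac12(\xi\wedge e+J\xi\wedge Je),\qquad\Omega=w\,J\xi\wedge Je .
\]
The error is
\[
-\tfrac{\sqrt c}2\,\xi e\T+\Bigl(\tfrac{\sqrt d}2+w\sqrt2\Bigr)J\xi\,(Je)\T
-\Bigl(\tfrac{\sqrt2}2+w\sqrt d\Bigr)Je\,(J\xi)\T .
\]
For the best $w\in\R$ its squared norm is
\[
\frac c4+\frac{(2-d)^2}{4(2+d)}=\frac c4+\frac{c^2}{4(4-c)}\le\frac c2 .
\]
The errors for different basis vectors occupy different matrix entries. So (3.3) holds with
$\theta=\frac12$ for all $p$. \qed

\St{Proposition 4.2} {\sl The two exceptional determinants satisfy the angle condition.}

\pf Let $\h\subset\mathfrak{so}(n)$ be the Lie algebra, $Q_A(\omega)=\bra{A\omega}\omega$ on
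$\h$, and $\g(A)=\det Q_A$. This is a G\aa rding--Dirichlet operator with $\G=\{Q_A>0\}$. For
any basis $\omega_j$ of $\h$ we have $\sum\omega_j\omega_j\T\in\G^*$, by (2) in Section 2.
Given $a=D_AF$, take the basis $Q_A$-orthonormal. Then $a=\sum\omega_j\omega_j\T$.

Let $\pi$ be orthogonal projection onto $\h$. Both groups are transitive on orthonormal
pairs. Hence $|\pi(\xi\wedge z)|^2=\varrho\,|\xi\wedge z|^2$, where
$\varrho=\dim\h/\dim\mathfrak{so}(n)$ is $\frac23$ or $\frac34$. Because of the last term in
(3.2), we may replace $p$ by its component orthogonal to $\xi$. Define
\[
h(\omega)=\tfrac1{2\varrho}\,\pi(\xi\wedge\omega\T p),\qquad\Omega=\tfrac12\,\xi\wedge p,
\]
and let $\s(t)$ have the blocks $(e^{th}\omega_j)\,e^{t\Omega}$. By Schur's Lemma the trace of
$h\in{\rm End}(\h)$ is a multiple of $\bra\xi p$, so it is zero. For $A'\in\G$, the
$Q_{A'}$-Gram matrix of the $e^{th}\omega_j$ therefore has determinant $\g(A')/\g(A)$. Its
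trace is $\bra{\s(t)\s(t)\T}{A'}$. Since $\tr\ge N+\log\det$ on positive matrices, we get
$F^*(\s(t)\s(t)\T)\ge-F(A)=F^*(a)$. This is (3.1).

For $\omega\in\h$ put $z=\omega\T p$ and write $\pi(\xi\wedge z)=\varrho\,\xi\wedge z+\eta$.
Then $\eta$ is skew, $\eta\perp\xi z\T$, and $|\eta|^2\le2\varrho(1-\varrho)|z|^2$. We find
\[
h(\omega)+\omega\Omega-\xi p\T\omega
=\Bigl(-\tfrac12\xi z\T+\tfrac1{2\varrho}\eta\Bigr)+\tfrac12(\omega\xi)p\T .
\]
The bracket has squared norm at most
$(\frac14+\frac{1-\varrho}{2\varrho})|z|^2\le\frac12|z|^2$. Summing over the blocks gives the
second inequality in (3.2). The first holds because $h$ and $\Omega$ are bounded. \qed

\Sec{5. Compactness in the Uniform Norm}

In this section and the next, $\g$ is any complete $G$-invariant operator. The matrix
$b=D_IF>0$ is $G$-invariant, so it defines a tensor on $X$. For admissible $u$ we have
$\bra b{A[u]}>0$, and therefore
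\[
\bra b{\Hess u+Z(du)}\ge-C. \tag{5.1}
\]

\St{Proposition 5.1} {\sl The set $\mathcal F$ of smooth admissible $u$ with $\sup u=0$ and
$\g(A[u])\le C_0$ is precompact in $C^0(X)$.}

\pf The left side of (5.1) is a fixed smooth linear elliptic operator. By the usual
compactness of normalized subsolutions, $\mathcal F$ is precompact in $L^1(X)$.

Let $u\in\mathcal F$, let $v$ be admissible, let $0<\delta<1$, and put $w=u-(1-\delta)v$. We
claim that
\[
\vol\{w\le\min w+\delta\}\ \ge\ \mu(\delta)>0, \tag{5.2}
\]
with $\mu(\delta)$ independent of $u$ and $v$. Take a normal coordinate ball $|x|\le r_0\le1$
of fixed radius about a minimum point of $w$, and let $\eta>0$ be small. For
$|\ell|<\eta r_0/2$ the function $w+\eta|x|^2-\ell\cdot x$ has its minimum in the interior.
Let $\mathcal C$ be the set of all these minimum points. On $\mathcal C$,
\[
D^2w\ge-2\eta I,\qquad|Dw|\le3\eta,\qquad w\le\min w+\eta .
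\]
Choose $\eta=\eta(\delta)\le\delta$ so that
$P\equiv\delta\kappa I+\Hess w+Z(dw)\ge\frac12\delta\kappa I$ on $\mathcal C$. Since
\[
A[u]=(1-\delta)A[v]+\delta(\chi-\kappa I)+P,
\]
we have $\g(P)\le C_0$ there. Each $\lambda_j(P)$ is at least $\delta\kappa/2$, so
$\bra bP=\sum\lambda_j(P)\le C_\delta$. Thus $P$, and hence $D^2w$, is bounded on
$\mathcal C$. The gradient of $w+\eta|x|^2$ maps $\mathcal C$ onto the ball
$|\ell|<\eta r_0/2$. The area formula now gives (5.2).

With $v=0$, (5.2) and the $L^1$ bound show that $\mathcal F$ is uniformly bounded. With
$v\in\mathcal F$, we have $v-u\ge\max(v-u)-C\delta$ on the set in (5.2). Hence
\[
\max(v-u)\le C\delta+\|u-v\|_{L^1}/\mu(\delta).
\]
So a sequence in $\mathcal F$ which is Cauchy in $L^1$ is Cauchy in $C^0$. \qed

\Sec{6. Differentiating the Equation by Duality}

Let $u$ be a smooth solution of (2.2), with $c$ absorbed into $f$. Constants $C$ and
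$O(\cdot)$ depend only on the background data and on $\|f\|_{C^2}$. Put
\[
H=\Hess u,\quad A=A[u],\quad a=D_AF,\quad Lw=\bra a{\Hess w+Z(dw)},
\]
\[
K=1+\sup|\nabla u|,\qquad T=\tr a=|\s|^2,\qquad S=|H\s|/K .
\]
Here $\s$ is any matrix with $\s\s\T=a$. By Lemma 2.1, $T\ge1/C$. Also
$|A\s|\le K(S+C\sqrt T)$. From (3) in Section 2,
\[
-Lu\ge\kappa T-N,\qquad L(v-u)\ge-N\quad\text{for admissible }v. \tag{6.1}
\]
By (5.1), $|H|\le C\max\{K,\lambda_{\max}(H)\}$, where $\lambda_{\max}$ is the largest
ordinary eigenvalue. By the Ricci identities, $\nabla H$ is totally symmetric up to $O(K)$,
and for $|\xi|=1$
\[
\nabla^2_{z,z}H(\xi,\xi)-\nabla^2_{\xi,\xi}H(z,z)
=2\bra{R_z\xi}{H\xi}-2\bra{R_\xi z}{Hz}+O(K|z|^2). \tag{6.2}
\]

Consider a unit speed geodesic from a point $x_0$. Parallel translate a $G$-frame along it,
and let $A(t)$ be the matrix of $A[u]$ in the translated frame. That frame differs from a
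$G$-frame by some $k(t)\in{\rm O}(n)$ with $k(0)=I$ and $|\dot k|+|\ddot k|\le C$. The
equation reads
\[
F\bigl(k(t)\T A(t)k(t)\bigr)=f(t). \tag{6.3}
\]

\St{Lemma 6.1} \ $L|\nabla u|^2\ge K^2(S^2-CT)$.

\pf Differentiating (6.3) in a unit direction $e$ gives
$\bra a{\dot A}+2\bra{A\s}{\dot k\s}=\dot f$, with $\dot A=\nabla_eH+Z(He)+O(K)$. Hence
\begin{align*}
\tfrac12L|\nabla u|^2&=|H\s|^2+\bra a{\nabla_{\nabla u}H+Z(H\nabla u)}+O(K^2T)\\
&\ge K^2\bigl(S^2-CS\sqrt T-CT\bigr)\ \ge\ K^2(\tfrac12S^2-CT). \tag*{$\square$}
\end{align*}

The next lemma is the heart of the matter. The inequality (2.1) takes the place of the
second derivative of $F$, and all third derivatives of $u$ cancel, including those produced
by torsion.

\St{Lemma 6.2} {\sl Suppose $\Lambda$ is smooth and $H\le\Lambda I$ near $x_0$. Suppose that
at $x_0$ we have $H\xi=\lambda\xi$ with $|\xi|=1$ and $\lambda=\Lambda(x_0)\ge K$. Let $\s(t)$
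satisfy (3.1) for $a=a(x_0)$. Take the geodesic in the direction $\xi$, and put
$\tau(t)=k(t)\s(t)$ and $Y=\dot\tau(0)$. Then at $x_0$}
\[
L\Lambda\ge-4\bra{\xi(\nabla\Lambda)\T\s}Y-2\lambda|Y|^2
-C\lambda\bigl(T+\sqrt T|Y|\bigr)-CK|Y|^2-2|A\s||\ddot\tau| .
\]

\pf By (2.1), (3.1) and (6.3), the function $\bra{A(t)\tau(t)}{\tau(t)}-f(t)$ is at least
$N+F^*(a)$, with equality at $t=0$. Therefore
\[
\bra a{\ddot A}+4\bra{\dot A\s}Y+2\bra{AY}Y+2\bra{A\s}{\ddot\tau}\ge-C. \tag{6.4}
\]
Put $B=\nabla_\xi H$. Since $\Lambda I-H\ge0$ vanishes on $\xi$ at $x_0$, we have
$\nabla_zH(\xi,\xi)=d\Lambda(z)$ for all $z$. So $B\xi=\nabla\Lambda+O(K)$, and
\[
A=H+O(K),\qquad\dot A=B+O(\lambda),\qquad
\ddot A=\nabla^2_{\xi,\xi}H+Z(d\Lambda)+O(\lambda).
\]
Write $\mathcal Q=\bra a{\nabla^2_{\xi,\xi}H}+4\bra{B\s}Y+2\bra{HY}Y$. Then (6.4) gives
\[
\mathcal Q+\bra a{Z(d\Lambda)}\ge-C\lambda\bigl(T+\sqrt T|Y|\bigr)-CK|Y|^2-2|A\s||\ddot\tau|. \tag{6.5}
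\]

Now let $z$ and $y$ be corresponding columns of $\s$ and $Y$. Along the geodesic with
velocity $z$, in a parallel frame, $(\Lambda I-H)(\xi+ty,\xi+ty)$ is non-negative and
vanishes at $t=0$. Its second derivative there gives
\begin{multline*}
\Hess\Lambda(z,z)\ge\nabla^2_{z,z}H(\xi,\xi)+4\nabla_zH(\xi,y)+2H(y,y)\\
-4\,d\Lambda(z)\bra\xi y-2\lambda|y|^2 .
\end{multline*}
Commute derivatives, using $|H|\le C\lambda$, and sum over the columns:
\[
\bra a{\Hess\Lambda}\ge\mathcal Q-4\bra{\xi(\nabla\Lambda)\T\s}Y-2\lambda|Y|^2
-C\lambda\bigl(T+\sqrt T|Y|\bigr).
\]
Adding (6.5) eliminates $\mathcal Q$. \qed

\Sec{7. The Existence Theorems}

\St{THEOREM 7.1} {\sl Suppose $\g$ is $G$-invariant and satisfies the angle condition. Then
on any compact manifold with a $G$-structure, (2.2) has a unique smooth solution $(u,c)$ for
each smooth $f$.}

\medskip
The main step is the a priori estimate
\[
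\sup|\Hess u|\le CK. \tag{7.1}
\]

\St{Proof of (7.1)} We shall choose constants $D\ge1$, $\beta\in(0,1]$ and $\delta>0$, in that
order. By Proposition 5.1, $|u|\le C$, and there is a finite set of smooth admissible
functions, independent of $u$, which contains some $v$ with $|v-u|\le\delta$. Constants $C$
will not depend on $D,\beta,\delta$ or this finite set. Constants $C'$ may depend on them.

Put $\psi=e^{-Du}\ge1$ and
\[
\Phi=\psi+\beta\,\frac{|\nabla u|^2}{K^2}+\frac{(v-u+\delta)^2}{4\delta}.
\]
Let $x_0$ be a maximum point of $e^\Phi\lambda_{\max}(H)$. Let $\lambda$ be the largest
eigenvalue of $H$ there, with unit eigenvector $\xi$. Since $0\le\Phi\le C'$, it suffices to
prove $\lambda\le C'K$. So we may assume that $\lambda/K$ exceeds any given constant $C'$.

At $x_0$ put $w_1=|\s\T\nabla u|$ and $w_2=|\s\T\nabla(v-u)|$. Note that
$0\le(v-u+\delta)/2\delta\le1$. By (6.1) and Lemma 6.1,
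\[
L\Phi\ge D^2\psi w_1^2+D\psi(\kappa T-N)+\beta(S^2-CT)+\frac{w_2^2}{2\delta}-N. \tag{7.2}
\]

For an upper bound apply Lemma 6.2 to $\Lambda=\lambda e^{\Phi(x_0)-\Phi}$. With
$q=\nabla\Phi$ we have $\nabla\Lambda=-\lambda q$ and
$L\Lambda=\lambda(|\s\T q|^2-L\Phi)$. Completing the square gives
\[
L\Phi\le2|Y-\xi q\T\s|^2-|\s\T q|^2+C\bigl(T+\sqrt T|Y|\bigr)+\mathcal E, \tag{7.3}
\]
where $\mathcal E=\lambda^{-1}(CK|Y|^2+2|A\s||\ddot\tau|)$. The first two terms on the right
account for the constant $\frac12$ in the angle condition.

We now choose the curve. The vector $p=-D\psi\nabla v$ has length at most $C'$. Apply
Definition 3.1 in the direction of $p$ with $\e=1/C'$, and replace $t$ by $|p|t$. This gives
a curve with
\[
|\ddot\s|\le C'\sqrt T,\qquad
|\dot\s-\xi p\T\s|\le\tfrac1{\sqrt2}|\s\T p|+\sqrt T+C'|\s\T\xi| .
\]
In particular $|Y|+|\ddot\tau|\le C'\sqrt T$. Moreover
$|\s\T\xi|=|\s\T H\xi|/\lambda\le KS/\lambda$. Since $\lambda/K$ is large, we may assume
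\[
C'|\s\T\xi|\le\beta S,\qquad\mathcal E\le T+\tfrac14\beta S^2 .
\]
Put $x=|\s\T q|$ and $y=\sqrt T+D\psi w_2+\beta S$. From
\[
q-p=\Bigl(D\psi+\frac{v-u+\delta}{2\delta}\Bigr)\nabla(v-u)+\frac{2\beta}{K^2}H\nabla u
\]
we get $|\s\T(q-p)|\le2y$. Similarly $x\le D\psi w_1+2y$. Since $Y=\dot\s+\dot k\s$, it
follows that
\[
|Y-\xi q\T\s|\le\tfrac1{\sqrt2}x+Cy,\qquad|Y|\le2x+Cy .
\]
So the terms in $x^2$ cancel in (7.3), and
\[
L\Phi\le C(xy+y^2)+\mathcal E\le D^2\psi w_1^2+C\psi y^2+\mathcal E .
\]
Comparing with (7.2), we obtain, for a constant $C_1$ of the first kind,
\[
(D\kappa-C_1)\psi T+\beta\bigl(\tfrac34-C_1\psi\beta\bigr)S^2
+\bigl(\tfrac1{2\delta}-C_1D^2\psi^3\bigr)w_2^2\le N(D\psi+1).
\]
Choose $D$ with $D\kappa\ge C_1+1$. This fixes a uniform upper bound $\bar\psi$ for $\psi$.
Then choose $\beta\le1/(4C_1\bar\psi)$ and $\delta\le1/(2C_1D^2\bar\psi^3)$. We conclude that
$T+S^2\le C'$ at $x_0$. By Lemma 2.1, $a\ge I/C'$ there. Hence
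$\lambda^2\le C'K^2S^2\le C'K^2$. \qed

\St{Proof of Theorem 7.1} Taylor's formula along geodesics gives
$|\nabla u|^2\le C\sup|u|\,\sup|H|$. With (7.1) this yields $K\le C$, and so
$\|u\|_{C^2}\le C$.

Thus $A[u]$ stays in a compact set $\mathcal K\subset\G$. On $\mathcal K$, $F$ agrees with the
minimum of its tangent affine functions at points of $\mathcal K$. That minimum $\widetilde F$
is concave and uniformly elliptic on all of $S(n)$. In a chart the equation is
$\widetilde F(e\T D^2u\,e+h)=f+c$, with $e(x)$ smooth and invertible and $h(x)$ uniformly
Lipschitz. The Evans--Krylov--Caffarelli estimates [CC, Theorems 6.6 and 8.1] bound $u$ in
$C^{2,\alpha}$. Schauder theory bounds all higher derivatives.

Now consider $F(A[u_t])=(1-t)F(\chi)+tf+c_t$, which is solved by $(0,0)$ at $t=0$. Looking at
the extrema of $u_t$ gives $|c_t|\le\sup|f-F(\chi)|$. So the estimates are uniform, and the
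set of solvable $t\in[0,1]$ is closed. The linearization $(w,c)\mapsto Lw-c$ maps
$(C^{2,\alpha}/\R)\times\R$ to $C^\alpha$ with index zero. It is injective by the maximum
principle. So the set is also open. \qed

\medskip
Proposition 4.1 now gives the following.

\St{Corollary 7.2} {\sl The Calabi--Yau Theorem holds for $\g_{\rm Lag}$ on every compact
almost hermitian manifold.}

\medskip
From here on $\chi=I$ and $Z=0$.

\St{THEOREM 7.3} {\sl Let $\g$ be any complete $G$-invariant operator. If the $G$-structure is
torsion-free and $R_\xi\in\overline\G$ for all $\xi$, then the Calabi--Yau Theorem holds for
$\g$ on $X$.}

\pf Only (7.1) needs a new proof. Put $\Phi=|\nabla u|^2/K-DKu$. Let $x_0$ maximize
$\lambda_{\max}(H)+\Phi$, and define $\lambda,\xi$ as before. We can take $k\equiv I$ in
(6.3), so concavity gives $\bra a{\nabla^2_{\xi,\xi}H}\ge-C$. By (6.2), at $x_0$,
\[
-L\Phi\ge2\lambda\bra a{R_\xi}-CK(T+S\sqrt T).
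\]
We may assume $\lambda>0$, and $\bra a{R_\xi}\ge0$ by hypothesis. On the other hand
$L\Phi\ge K(S^2-CT+D\kappa T-DN)$. For large $D$ this gives $T+S^2\le C'$. Lemma 2.1 then
gives $\lambda\le C'K$, and (7.1) follows since $|\Phi|\le C'K$. \qed

\medskip
On $\HH^m$ let $J_0=I$, let $J_1,J_2,J_3$ be the complex structures, and put
$A_\HH=\frac14\sum J_i\T AJ_i$. The {\bf quaternionic Monge--Amp\`ere operator} is the Moore
determinant of $A_\HH$.

\St{Corollary 7.4} {\sl Let $\g$ be ${\rm Sp}(m){\rm Sp}(1)$-invariant, $m\ge2$, and depend
only on $A_\HH$. Then the Calabi--Yau Theorem holds for $\g$ on every compact
quaternion-K\"ahler $4m$-manifold of non-negative scalar curvature.}

\pf The curvature tensor is a non-negative multiple of that of $\HH P^m$, plus a tensor $W$
of hyperk\"ahler type [Be, Ch.~14]. By the Bianchi identity, $W_\xi(z,z)+W_\xi(J_1z,J_1z)$ is
the bisectional curvature $W(z,J_1z,J_1\xi,\xi)$. This changes sign when $z$ is replaced by
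$J_2z$. So $(W_\xi)_\HH=0$, and $R_\xi\in\overline\G$. \qed

\Sec{8. Persistence of a Cusp}

Both counterexamples have the same mechanism. Let $r$ be the distance to a totally geodesic
submanifold $\Sigma$. We choose $f$ so that a solution rises like $r^\alpha$, $\alpha<1$, at
one small scale. Negative curvature permits a barrier $w(x)r^\alpha$ of Pogorelov type in
which $w$ vanishes on the boundary of a domain in $\Sigma$. This carries the rise to the
next scale, with a small error. The errors are paid for by shrinking the domain.

Fix $0<\alpha<1$, $\gamma\ge1$, $0<\tau_0<1$ and $c_0,C_*>0$. Let $v:\mathcal D\to[0,1]$ be a
function on a set $\mathcal D$, and put $\mathcal D_\tau=\{v\ge\tau\}$. For
$0\le\tau\le\tau_0$ let $V_\tau(x,r)$ be functions on $\mathcal D_\tau\times(0,R]$ which are
non-decreasing in $\tau$. Consider the statement
\[
V_\tau(\cdot,\rho)\ge c_0\,\rho^\alpha(v-\tau)^\gamma\quad\text{on }\mathcal D_\tau .
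\tag*{$P(\tau,\rho)$}
\]

\St{Lemma 8.1} {\sl Suppose that for all $\tau\le\tau_0$ and $\rho\le R$,
\[
P(\tau,\rho)\quad\Longrightarrow\quad
V_\tau(\cdot,\rho/2)\ge c_0(\rho/2)^\alpha(v-\tau)^\gamma-C_*\rho\ \text{ on }\mathcal D_\tau. \tag{8.1}
\]
If $R\le R_0(\alpha,\gamma,\tau_0,c_0,C_*)$ and $P(0,R)$ holds, then $P(\tau_0,2^{-j}R)$ holds
for all $j\ge0$.}

\pf Put $r_j=2^{-j}R$ and define $d_j$ by $c_0r_{j+1}^\alpha d_j^\gamma=C_*r_j$. Then
$\sum d_j\le CR^{(1-\alpha)/\gamma}\le\tau_0$ for small $R$. Since
$z^\gamma-d^\gamma\ge(z-d)^\gamma$ for $z\ge d\ge0$, (8.1) shows that $P(\tau,r_j)$ implies
$P(\tau+d_j,r_{j+1})$. Use induction, and then increase $\tau$ to $\tau_0$. \qed

\Sec{9. Between the Real and Complex Determinants}

\St{THEOREM 9.1} {\sl For each $\frac12<s<1$ there are a K\"ahler metric on a Hirzebruch
surface and a smooth $f$ for which (1.1), with $\g=\g_s$, has no $C^2$ solution.}

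\medskip
In this section $t$ takes only the two values $s$ and $1-s$. For a metric
$dx^2+b(x)^2d\phi^2$ on $\Sigma=S^2$, with a pole at $x=0$, put $\beta=b'/b$. For functions of
$x$ put
\[
\mathcal L_t\vf=1+t\vf''+(1-t)\beta\vf' .
\]

\St{Lemma 9.2} {\sl There are such a metric, numbers $0<x_1<x_2<x_3$, and a function
$\vf(x)\in C^2(\Sigma)$ such that

(a) $\min_t\mathcal L_t\vf\ge0$, with equality for $x\le x_3$, and

(b) $\mathcal L_s\vf\ge2s-1$ on $[x_1,x_3]$.}

\pf Start with $b=x$ and $\vf=-x^2/2$. Continue $y=\vf'$ by the equation
$y'=-\min_t\{(1+(1-t)\beta y)/t\}$, which says that $\min_t\mathcal L_t\vf=0$. Let $\beta$
decrease to $0$. Then $y'=-1/s$, and we keep $\beta=0$ until $y<-1/s$. Now raise $\beta$ to
$1$ and keep it there on an interval $[x_1,x_3]$, with $x_2$ any interior point.

While $0\le\beta\le1$ the inequality $y\le-1/s$ persists, because the right side of the
equation is $\le0$ at $y=-1/s$. On $[x_1,x_3]$, $\mathcal L_{1-s}\vf\ge0$ then gives $y'\ge0$.
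Hence $\mathcal L_s\vf=\mathcal L_{1-s}\vf+(2s-1)(y'-y)\ge2s-1$.

After $x_3$ return to $\beta=0$. There (a) only requires $y'\ge-1/s$. So we can make
$y\equiv0$, and then close up the sphere. \qed

\St{The Surface} Fix $\ell\ge1$ with $(1-s)\ell^2\ge4\sup(\vf')^2$. Let $k$ be a large number,
to be chosen, with $k\,{\rm Area}(\Sigma)\in2\pi\mathbb Z$. Take a circle bundle over $\Sigma$
with a connection form $\eta$ whose curvature is $k$ times the area form. For
$0\le r\le\pi\ell$ put
\[
\vartheta=\frac r{2\ell},\quad h=\ell\sin2\vartheta,\quad\mu=1+2k\ell^2\sin^2\vartheta,\quad
\nu=\frac{\mu'}{2\mu}\le\frac{\cot\vartheta}{2\ell}.
\]
Since $\mu'=kh$, the metric $\mu\,g_\Sigma+dr^2+h^2\eta^2$ is K\"ahler (Calabi's ansatz). It
closes up smoothly on a Hirzebruch surface $X$, with $\Sigma=\{r=0\}$. A 2-torus acts by
holomorphic isometries, and its invariant functions are the functions $U(x,r)$.

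Use the frame $e_1=\mu^{-1/2}\partial_x$, $e_2=Je_1$, $e_3=\partial_r$, $e_4=Je_3$. From
$\nabla_{e_2}e_3=\nu e_2$ and $\nabla J=0$ we get $\nabla_{e_2}e_4=-\nu e_1$. The non-zero
entries of $\Hess U$ are
\begin{align*}
H_{11}&=U_{xx}/\mu+\nu U_r,&H_{33}&=U_{rr},&H_{13}&=\mu^{-1/2}(U_{xr}-\nu U_x),\\
H_{22}&=\beta U_x/\mu+\nu U_r,&H_{44}&=(h'/h)U_r,&H_{24}&=\mu^{-1/2}\nu U_x .
\end{align*}
So for $A=A[U]$ the matrix in (1.2) is $B_s\oplus B_{1-s}$, where the $2\times2$ matrix
$B_t=B_t[U]$ is given by
\[
\begin{aligned}
B_t^{11}&=1-\mu^{-1}+\mu^{-1}\mathcal L_tU+\nu U_r,\\
B_t^{22}&=1+tU_{rr}+(1-t)(h'/h)U_r,\\
B_t^{12}&=\mu^{-1/2}\bigl(tU_{xr}+(1-2t)\nu U_x\bigr).
\end{aligned} \tag{9.1}
\]
Fix $\alpha$ with $2-1/s<\alpha<1$. Then $d_t\equiv t\alpha+1-2t>0$ for both $t$.

\St{Lemma 9.3. (A Global Barrier)} {\sl Put
$\zeta(r)=\ell^2\sin\vartheta+\e_0\sin^\alpha\vartheta$. For small $\e_0>0$ we have
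$B_t[\vf+\zeta]\ge0$ on $X-\Sigma$.}

\pf The first term of $\zeta$ contributes
$-\frac t4\sin\vartheta+(1-t)\frac{1-2\sin^2\vartheta}{4\sin\vartheta}$ to $B_t^{22}$. The
second is smooth off $\Sigma$, and contributes at least $-C\e_0$ because $d_t>0$. So
$B_t^{22}\ge(1-s)/(4\sin\vartheta)$ for small $\e_0$. Also
$B_t^{11}\ge\nu\zeta'\ge\frac12\nu\ell\cos\vartheta$. Hence
\[
B_t^{11}B_t^{22}\ge\tfrac18(1-s)\ell\,\nu\cot\vartheta\ge\tfrac14(1-s)\ell^2\nu^2
\ge(B_t^{12})^2. \tag*{$\square$}
\]

Fix $c_0\in(0,1]$ with $\zeta\ge2c_0r^\alpha$ for $r\le1$. On the disc
$\mathcal D=\{x\le x_2\}$ take a smooth $v(x)$ with $v=1$ for $x\le x_1$, $v'<0$ on
$(x_1,x_2]$, and $v(x_2)=0$. Put $\tau_0=\frac14$, and write
$\mathcal D_\tau=\{x\le x(\tau)\}$.

\St{Lemma 9.4. (Local Barriers)} {\sl One can choose $\gamma\ge2$ and $k$ so that for all
small $\rho$ and all $\tau\le\tau_0$ the function
\[
\Theta=(1-\rho)\vf+2r^2/\rho+c_0(v-\tau)^\gamma r^\alpha
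\]
is admissible, with $\g_s(A[\Theta])>1$, on $\{v>\tau,\ 0<r\le\rho\}$.}

\pf Put $z=v-\tau$. Since $\nu=kr/2+O(r^3)$, the contribution of $z^\gamma r^\alpha$ to $B_t$
is the symmetric matrix
\[
M_t=\begin{pmatrix}
r^\alpha z^{\gamma-2}(P_t+O(r^2))&r^{\alpha-1}z^{\gamma-1}(t\alpha\gamma v'+O(r^2))\\
*&r^{\alpha-2}z^\gamma(\alpha d_t+O(r^2))
\end{pmatrix},
\]
where $P_t=t\gamma(\gamma-1)(v')^2+\gamma z(tv''+(1-t)\beta v')+\frac12\alpha kz^2$. Its Schur
complement is $r^\alpha z^{\gamma-2}(Q_t+O(r^2))$, with
\[
Q_t=t\gamma\Bigl(\frac{\gamma(1-2t)}{d_t}-1\Bigr)(v')^2
+\gamma z\bigl(tv''+(1-t)\beta v'\bigr)+\tfrac12\alpha kz^2 .
\]
For $t=1-s$ we have $1-2t>0$, and we choose $\gamma$ to make the first coefficient positive.
(This is impossible at $s=\frac12$.) Where $z\le\frac14$, $|v'|$ is bounded below. So
$Q_{1-s}$ is uniformly positive for $z\le z_0$, with $z_0$ independent of $k$ and $\tau$.
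Choose $k$ to make it uniformly positive for $z\ge z_0$ as well. Then for small $r$ we have
$M_{1-s}\ge0$. We also have $M_s\ge0$ for $x\le x_1$, and
$M_s\ge-Cr^\alpha\,{\rm diag}(1,0)$ on $[x_1,x_2]$.

The first two terms of $\Theta$ give $B_t^{11}\ge\rho+\frac12\mathcal L_t\vf$,
$B_t^{22}\ge3/\rho$ and $|B_t^{12}|\le C\rho$. By Lemma 9.2(b), $\frac12\mathcal L_s\vf$
absorbs the negative part of $M_s$. So each $B_t[\Theta]$ is positive definite, with
determinant at least $3-C\rho^2>1$. \qed

\St{Proof of Theorem 9.1} We shall choose a torus-invariant $f$. Suppose $u$ is a $C^2$
solution. By uniqueness $u=U(x,r)$. Put $\Psi=U-\vf$. Then
\[
\Psi(x,0)\text{ is non-decreasing for }x\le x_3, \tag{9.2}
\]
\[
\Psi(x,r)\ge\Psi(x,0)-r^2\quad\text{for }r\le1. \tag{9.3}
\]
Indeed, $\mathcal L_tU>0$ on $\Sigma$ for both $t$. By Lemma 9.2(a), $\Psi|_\Sigma$ has no
local maximum in the disc $\{x<x_3\}$, which gives (9.2). Integrating
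$B_s^{22}+B_{1-s}^{22}>0$ gives (9.3). By (9.2) the functions
\[
V_\tau(x,r)=\Psi(x,r)-\Psi(x(\tau),0)
\]
are non-decreasing in $\tau$.

\smallskip\noindent
{\bf Step 1.} {\sl If $e^{f+c}\le1$ on $\{x\le x_2\}$, then (8.1) holds for small $\rho$,
with constants independent of $f$.}

Minimize $U-\Theta$ over $\{x\le x(\tau),\ r\le\rho\}$. By Lemma 9.4 the minimum is not at an
interior point with $r>0$. It is not at an interior point with $r=0$, because there $\Theta$
has a cusp and $u$ is $C^1$. On the boundary, (9.3) and $P(\tau,\rho)$ give
$U-\Theta\ge\Psi(x(\tau),0)-C\rho$. This inequality therefore holds at $r=\rho/2$, which
gives (8.1). Now fix $R\le1$ small enough for this step and for Lemma 8.1.

\smallskip\noindent
{\bf Step 2.} {\sl The choice of $f$.}

For small $\delta$ let $\mathcal B=\{x_2<x<x_3,\ r<\delta\}$. Take $f=0$ on a non-empty
invariant open set $\mathcal O\Subset\mathcal B$, and $f$ equal to a negative constant outside
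$\mathcal B$. Integrating $\g_s(A)^{1/4}\le\frac14\tr A$ gives
$e^{c/4}\vol\mathcal O\le\vol X$. So the constant can be chosen in advance to ensure that
$e^{f+c}<\delta^4$ outside $\mathcal B$. In particular Step 1 applies.

The minimum of $u-(1-\delta)(\vf+\zeta)$ over $X$ is not on $\Sigma$, again because of the
cusp. At the minimum point Lemma 9.3 gives $\g_s(A[u])\ge\g_s(\delta I)=\delta^4$, so the
point lies in $\mathcal B$. By (9.2) and (9.3) the minimum value is at least
$\Psi(x_2,0)-C\delta^\alpha$. Hence for small $\delta$
\[
V_0(x,R)\ge\zeta(R)-C\delta^\alpha\ge c_0R^\alpha ,
\]
and $P(0,R)$ holds.

\smallskip
Lemma 8.1 and (9.2) now give $U(x_1,r)-U(x_1,0)\ge c_0(\frac34)^\gamma r^\alpha$ for all
$r=2^{-j}R$. This is impossible for a $C^1$ function. \qed

\Sec{10. Quaternionic Hyperbolic Manifolds}

Here $\g$ is the quaternionic Monge--Amp\`ere operator, $m\ge2$, and quaternionic hyperbolic
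space $\HH H^m$ has sectional curvature in $[-4,-1]$.

\St{THEOREM 10.1} {\sl Let $X$ be a compact manifold covered by $\HH H^m$ which contains a
closed embedded totally geodesic submanifold $\Sigma$ covered by a quaternionic line
$\HH H^1$. Then for some smooth $f$, (1.1) has no $C^2$ solution.}

\St{Note} Such $X$ exist for every $m$. The unitary group of the form
$-\sqrt2|z_0|^2+|z_1|^2+\dots+|z_m|^2$, over the quaternions with coefficients in
$\mathbb Z[\sqrt2]$, is a cocompact lattice in ${\rm Sp}(m,1)$, since the conjugate form is
definite (cf.\ [Bo]). Let $X$ be the quotient by a torsion-free normal subgroup of finite
index. The involution ${\rm diag}(1,1,-1,\dots,-1)$ descends to $X$. Take for $\Sigma$ the
component of its fixed set through the image of the origin.

\St{The Operator near $\Sigma$} Let $r$ be the distance to $\Sigma$. Let
$\Omega=\{r<r_1\}$ be a small tube, with nearest point projection $x:\Omega\to\Sigma$. The
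fibres are totally geodesic. Locally ${\rm Sp}(m-1)$ acts by isometries which fix $\Sigma$ and
are transitive on the normal spheres.

For $r>0$ the tangent space splits into quaternionic subspaces
$\mathcal H\oplus\HH\partial_r\oplus\mathcal V$, with $\mathcal H$ orthogonal to the fibre. The
Hessian of $r$ is $\tanh r$ on $\mathcal H$, $2\coth2r$ on $({\rm Im}\,\HH)\partial_r$, and
$\coth r$ on $\mathcal V$. On each level set of $r$, the map $x$ is a riemannian submersion
onto $(\Sigma,\cosh^2r\,g_\Sigma)$. For a function $U(x,r)$, $z\in\mathcal H$ and $i=1,2,3$,
\begin{align*}
\Hess U(z,\partial_r)&=dU_r(z)-\tanh r\;dU(z),\\
\Hess U(J_iz,J_i\partial_r)&=-dU(J_i\nabla_{J_iz}\partial_r)=\tanh r\;dU(z).
\end{align*}
The mixed terms involving $\mathcal V$ vanish by symmetry. So the entries of $B=4A[U]_\HH$ are
\[
\begin{aligned}
B^{11}&=4+\frac{\Delta_\Sigma U}{\cosh^2r}+4U_r\tanh r,&
|B^{12}|&=\frac{|\nabla_\Sigma(U_r+2U\tanh r)|}{\cosh r},\\
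B^{22}&=4+U_{rr}+6U_r\coth2r,&B^{jj}&=4+4U_r\coth r\quad(j\ge3),
\end{aligned} \tag{10.1}
\]
and $4^m\g=(B^{11}B^{22}-|B^{12}|^2)\prod_{j\ge3}B^{jj}$.

\St{Proof of Theorem 10.1} The local symmetry does not extend to $X$. So we first solve a
symmetric Dirichlet problem in the tube, and then glue.

\smallskip\noindent
{\bf Step 1.} {\sl The data.}

Write $\mathcal B_d$ for the open ball of radius $d$ about a fixed point of $\Sigma$. A point
has capacity zero in $\Sigma$. So we can fix a small $d\le1$ for which
$\mathcal D=\Sigma-\mathcal B_{3d}$ has first Dirichlet eigenvalue $\lambda_1<1$. Let $v\ge0$
be the eigenfunction, with maximum $1$. Let $\Delta_\Sigma\psi=-4$ on $\Sigma-\mathcal B_d$,
with zero boundary values, and put $\Lambda=(2+\max\psi)/d^2$.

For $y\in\overline{\mathcal B}_d$ and small $\e>0$ consider
\[
\Theta_y=\Lambda\bigl(\dist(x,y)^2+r^2/\e^2\bigr)\quad\text{on }\{\dist(x,y)\le d,\ r\le\e\}.
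\]
It has $B^{11}\le C$ and $B^{jj}\le C\e^{-2}$ for $j\ge2$. So wherever it is admissible,
$\g(A[\Theta_y])<C_1\e^{2-2m}$, with $C_1\ge1$ independent of $\e$. Choose a smooth function
$f_0(x,r)$, supported in $\{x\in\mathcal B_{3d},\ r<2\e\}$, with
\[
1\le e^{f_0}\le C_1\e^{2-2m},
\]
and with equality on the right on $\{x\in\overline{\mathcal B}_{2d},\ r\le\e\}$.

\smallskip\noindent
{\bf Step 2.} {\sl The Dirichlet problem.}

Consider viscosity solutions of $\g(A[u])=e^{f_0}$ in $\Omega$, with $u=0$ on $\partial\Omega$,
where $\g$ is replaced by $0$ outside $\G$. The subequation
$\{A[u]\in\G,\ \g(A[u])\ge e^{f_0}\}$ is locally affinely jet-equivalent to one with constant
coefficients. By [HL$_2$, Theorem 10.1], comparison holds between its uniformly strict
subsolutions and its supersolutions. By (10.1), $w_0=\Lambda'(r^2-r_1^2)$ is a smooth strict
subsolution for large $\Lambda'$. By convexity, $(1-\delta)w+\delta w_0$ is uniformly strict
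for any subsolution $w$. So comparison holds in general.

Since $0$ is a supersolution, Perron's method [CIL, Theorem 4.1] gives a solution
$u\in C(\overline\Omega)$. Its maximum over the normal spheres is a subsolution with the same
boundary values. Hence $u=U(x,r)$.

The function $-C_0\e^2/(r^2+\e^2)$ has $B^{11}\ge4$, $B^{12}=0$, and
$B^{jj}\ge4+8C_0\e^4(r^2+\e^2)^{-3}$ for $j\ge2$. So it is a subsolution for some $C_0$
independent of $\e$, and
\[
-\frac{C_0\e^2}{r^2+\e^2}\le u\le0. \tag{10.2}
\]

\noindent
{\bf Step 3.} {\sl Gluing.}

We use Savin's theorem [Sa, Theorem 1.1]. It concerns an elliptic equation which has $0$ as
a solution, and which is smooth and uniformly elliptic near the zero jet. It says that
viscosity solutions which are small enough in $C^0$ are $C^{2,\alpha}$ in the interior, with
norm as small as we please. By (10.2) this applies on $\{r_1/4<r<r_1\}$ as $\e\to0$. So $u$ is
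smooth and $C^2$-small near the shell $\{r_1/2\le r\le3r_1/4\}$.

Cut $u$ off to zero across this shell. We obtain $\hat u\in C(X)$, which is smooth and
admissible on $\{r\ge r_1/2\}$. Define $f=\log\g(A[\hat u])$ there and $f=f_0$ on
$\{r\le r_1/2\}$. Then $f\in C^\infty(X)$, and $\hat u$ is a viscosity solution of
$\g(A[\hat u])=e^f$ on $X$.

Suppose (1.1) has a $C^2$ solution $(\tilde u,c)$ for this $f$. Testing at the extrema of
$\hat u-\tilde u$ gives $c=0$. By concavity, $\hat u-\tilde u$ is a viscosity subsolution of
the equation linearized at $\tilde u$. By the strong maximum principle it is constant. Hence
{\sl $u$ is $C^2$ and admissible on $\{r<r_1/2\}$.} We show that this is impossible for small
$\e$.

\smallskip\noindent
{\bf Step 4.} {\sl The cusp.}

Put $\vf=u|_\Sigma$ and $V=U(x,r)-\vf(x)$. From $B^{11}>0$, $B^{22}>0$ and (10.2),
\[
\Delta_\Sigma\vf\ge-4,\qquad V\ge-2r^2,\qquad-C_0\le\vf\le0. \tag{10.3}
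\]
We apply Lemma 8.1 with $V_\tau=V$, $\alpha=\frac12$, $\gamma=2$ and $c_0=1$. Put $z=v-\tau$.
The contribution $M$ of $z^2r^{1/2}$ to (10.1) has $M^{jj}\ge0$ for $j\ge3$, and
\[
M^{11}=r^{1/2}\bigl(2|\nabla v|^2-2\lambda_1zv+2z^2+O(r^2)\bigr),
\]
\[
M^{22}=r^{-3/2}z^2\bigl(\tfrac54+O(r^2)\bigr),\qquad
|M^{12}|=r^{-1/2}z\bigl(|\nabla v|+O(r^2)\bigr).
\]
The Schur complement is $r^{1/2}(Q+O(r^2))$, with
\[
Q=\tfrac65|\nabla v|^2+2z^2-2\lambda_1zv .
\]
At $\tau=0$ this is positive on the compact set $\mathcal D$, because $\lambda_1<1$ and
$\nabla v\ne0$ on $\partial\mathcal D$. Fix $\tau_0$ so that it is uniformly positive for
$\tau\le\tau_0$. Then $M\ge0$ for small $r$.

Next put $U_0=(1-\rho)\vf/\cosh^2r+r^2/\rho$. The factor $\cosh^{-2}r$ makes $B^{12}[U_0]=0$.
By (10.3), for $r\le\rho$ and $\rho$ small, $B^{11}[U_0]\ge4\rho$ and $B^{jj}[U_0]\ge5/\rho$
for $j\ge2$. So $\Theta=U_0+z^2r^{1/2}$ is admissible, with $\g(A[\Theta])>1=e^{f_0}$, on
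$\{v>\tau,\ 0<r\le\rho\}$.

As in Section 9, the minimum of $U-\Theta$ over $\{x\in\mathcal D_\tau,\ r\le\rho\}$ is
attained where $v=\tau$ or $r=\rho$. There it is at least $-C\rho$, by (10.3) and
$P(\tau,\rho)$. This proves (8.1) for small $\rho$, with constants independent of $\e$. Fix
$R<r_1/2$ small enough for this and for Lemma 8.1.

It remains to check $P(0,R)$. By Step 1, $u-\Theta_y$ has no interior maximum. On the boundary
of its domain it is at most $-\Lambda d^2$. So $\vf\le-\Lambda d^2$ on
$\overline{\mathcal B}_d$. Outside this ball $\vf-\psi$ is subharmonic, and therefore
$\vf\le-2$ on all of $\Sigma$. For small $\e$, (10.2) gives $U(\cdot,R)\ge-1$. So
$V(\cdot,R)\ge1$, and $P(0,R)$ holds.

At a maximum point of $v$, Lemma 8.1 now gives $V\ge(1-\tau_0)^2r^{1/2}$ for all $r=2^{-j}R$.
This contradicts the differentiability of $u$. \qed

\Sec{References}
\begingroup\small\parindent=0pt\parskip=3pt

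[Be] A. Besse, {\sl Einstein Manifolds}, Springer, 1987.

[Bl] Z. B\l ocki, {\sl On uniform estimate in Calabi--Yau theorem}, Sci. China Ser. A
{\bf 48} (2005), 244--247.

[Bo] A. Borel, {\sl Compact Clifford--Klein forms of symmetric spaces}, Topology {\bf 2}
(1963), 111--122.

[CC] L. Caffarelli and X. Cabr\'e, {\sl Fully Nonlinear Elliptic Equations}, AMS Colloq.
Publ. 43, 1995.

[CHZ] J. Chu, L. Huang and J. Zhang, {\sl Fully non-linear elliptic equations on compact
almost Hermitian manifolds}, Calc. Var. PDE {\bf 62} (2023).

[CIL] M. Crandall, H. Ishii and P.-L. Lions, {\sl User's guide to viscosity solutions of
second order partial differential equations}, Bull. AMS {\bf 27} (1992), 1--67.

[CTW] J. Chu, V. Tosatti and B. Weinkove, {\sl The Monge--Amp\`ere equation for
non-integrable almost complex structures}, J. Eur. Math. Soc. {\bf 21} (2019), 1949--1984.

[De] P. Delano\"e, {\sl \'Equations du type de Monge--Amp\`ere sur les vari\'et\'es
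riemanniennes compactes, I, II}, J. Funct. Anal. {\bf 40}, {\bf 41} (1981).

[Dq] R. Delloque, {\sl On polynomial complex Hessian equations I: Non-linear non-spectral
elliptic Hessian equations on Riemannian manifolds}, arXiv:2610.06529.

[DK] S. Dinew and S. Ko\l odziej, {\sl Liouville and Calabi--Yau type theorems for complex
Hessian equations}, Amer. J. Math. {\bf 139} (2017), 403--415.

[DS] S. Dinew and M. Sroka, {\sl On the Alesker--Verbitsky conjecture on hyperK\"ahler
manifolds}, Geom. Funct. Anal. {\bf 33} (2023).

[G\aa r] L. G\aa rding, {\sl An inequality for hyperbolic polynomials}, J. Math. Mech.
{\bf 8} (1959), 957--965.

[GS] B. Guo and J. Song, {\sl Stability and gradient estimates for fully nonlinear elliptic
equations on hermitian manifolds}, arXiv:2609.39726.

[GV] G. Gentili and L. Vezzoni, {\sl Fully non-linear elliptic equations on compact
hyperk\"ahler manifolds}, Calc. Var. PDE.

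[HL$_1$] F. R. Harvey and H. B. Lawson, Jr., {\sl Duality for G\aa rding operators and a new
inequality of GM/AM type}, arXiv:2609.28773.

[HL$_2$] ---------, {\sl Dirichlet duality and the nonlinear Dirichlet problem on Riemannian
manifolds}, J. Diff. Geom. {\bf 88} (2011), 395--482.

[HL$_3$] ---------, {\sl Lagrangian potential theory and a Lagrangian equation of
Monge--Amp\`ere type}, Surveys in Diff. Geom. {\bf 22} (2018), 217--257.

[HMW] Z. Hou, X.-N. Ma and D. Wu, {\sl A second order estimate for complex Hessian equations
on a compact K\"ahler manifold}, Math. Res. Lett. {\bf 17} (2010), 547--561.

[HZ] L. Huang and J. Zhang, {\sl Fully nonlinear elliptic equations with gradient terms on
compact almost Hermitian manifolds}, Math. Z. {\bf 303} (2023).

[HZZ] L. Huang, J. Zhang and X. Zhang, {\sl A second-order estimate linear in the gradient
for complex Hessian equations}, arXiv:2611.11176.

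[K] N. V. Krylov, {\sl Smoothness of the value function for a controlled diffusion process in
a domain}, Math. USSR-Izv. {\bf 34} (1990), 65--95.

[PR] V. Pidaparthy and Y. A. Rubinstein, {\sl Regularity via subequations}, arXiv:2611.14253.

[Sa] O. Savin, {\sl Small perturbation solutions for elliptic equations}, Comm. PDE {\bf 32}
(2007), 557--578.

[Sz] G. Sz\'ekelyhidi, {\sl Fully non-linear elliptic equations on compact Hermitian
manifolds}, J. Diff. Geom. {\bf 109} (2018), 337--378.

[TW] V. Tosatti and B. Weinkove, {\sl The complex Monge--Amp\`ere equation on compact
Hermitian manifolds}, J. Amer. Math. Soc. {\bf 23} (2010), 1187--1195.

[U] J. Urbas, {\sl Hessian equations on compact Riemannian manifolds}, in Nonlinear Problems
in Mathematical Physics and Related Topics II, Kluwer/Plenum, 2002, 367--377.

[Y] S.-T. Yau, {\sl On the Ricci curvature of a compact K\"ahler manifold and the complex
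Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\endgroup
\end{document}
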